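\documentclass[10pt,a4paper,envcountsame]{llncs}

\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Doc}{\mathrm{Doc}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\myparagraph}[1]{\vskip 0.3cm \noindent\textbf{#1.}}

\begin{document}

\title{Streamability of DTDs is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
A DTD is streamable if a finite automaton, reading the tags of a well-formed XML
document from left to right, can tell whether the document is valid. The question
of which DTDs are streamable goes back to Segoufin and Vianu (2002). We prove that
this property is undecidable. We treat it as a regular separability question, and
construct DTDs whose regular separators correspond to finite quotients of a given
finitely presented group.
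\end{abstract}

\section{Introduction}

This paper is about validating XML documents in constant memory.
A \emph{document} is a finite ordered tree written as a word: a node labelled $a$
contributes an opening tag $a$ and, after all its descendants, a closing tag $\bar a$.
A set $L$ of documents is \emph{streamable} if some regular language agrees with $L$
on all documents. On ill-formed words the regular language may behave arbitrarily.
The \emph{streamability problem}, also known as the \emph{weak validation problem},
asks whether a given DTD, or more generally a given regular tree language,
defines a streamable set.

Call two languages \emph{regular separable} if some regular language includes the
first and avoids the second. Streamability then says that the valid documents are
regular separable from the invalid ones.

\myparagraph{Motivation}
Checking that tags match requires a stack. When the producer of a document is trusted
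to match its tags, one may hope to check the schema with no stack at all.
Segoufin and Vianu~\cite{SV02} asked when this is possible. They gave necessary
conditions, and a decidable characterization for \emph{fully recursive} DTDs, where all
tags that lead to recursion are mutually recursive. Segoufin and
Sirangelo~\cite{SS07} showed that modular counting adds power to validators based on
local tests, studied the DTDs that can be validated in this way, and pointed out a
connection with the word problem for finite groups. B\'ar\'any, L\"oding and
Serre~\cite{BLS06} proved decidability under the weaker promise that opening and closing
tags are balanced, with no promise about their names. Barloy, Murlak and
Paperman~\cite{BMP21} solved the problem for tree languages that impose a regular
condition on all branches, or on some branch. To our knowledge, decidability has remained
open both for DTDs and for regular tree languages.

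Regular separability has meanwhile been classified for many models. It is decidable for
Parikh automata~\cite{CCLP17} and for vector addition systems~\cite{KM24}. It is
undecidable for context-free languages~\cite{SW76,Hunt82}, for visibly pushdown
languages~\cite{Kop16}, and for one-counter automata~\cite{CL19}, even alphabetically
bidirected ones~\cite{OZ26}. These negative results do not settle streamability. They
concern two languages chosen independently, and a separator may treat the words outside
both as it likes. A validator must classify every document. In this respect
streamability is closer to the regularity problem, which is decidable for visibly
pushdown languages, also relative to balanced words~\cite{BLS06}.

\myparagraph{Our contribution}
We prove that streamability is undecidable, already for DTDs. Our DTDs lie just outside
the decidable class of~\cite{SV02}: all their tags except the root are mutually recursive.

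The method has a parallel in the work of Clemente, Czerwi\'nski, Lasota and Paperman on Parikh
automata~\cite{CCLP17}. They view a run as a fixed skeleton with cycles pasted into it.
Using idempotents, they show that a regular separator learns no more about the cycles
than a finite quotient of the monoid $\mathbb N^m$ that counts them. Conversely, an
automaton can evaluate any such quotient. Regular separability thus becomes separability
by finite quotients of an algebraic structure.

We establish a noncommutative version of this correspondence. The skeleton is the root
of a document with its three children, and the cycles are the forests pasted below them.
The place of $\mathbb N^m$ is taken by a group whose relations are imposed by the rules of
the DTD. We show that every finite presentation can be encoded in such rules, and that no
finite automaton does better than a finite quotient of the presented group. Undecidability
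then follows from a theorem of Slobodskoi~\cite{Slo81}. That finite groups are relevant to
streamability was observed in~\cite{SS07}, and Slobodskoi's theorem has been applied to
finite semigroups before, for instance in~\cite{HKMST97}. Our contribution is the reduction.

The reduction has further consequences. The size of validators admits no computable bound.
Every finite simple group is needed to validate some DTD, so modular counting does not
suffice. Finally, by the homomorphism lemma of~\cite{CCLP17}, streamability of regular tree
languages is undecidable over two tags, while it is decidable over one.

\section{Preliminaries}

\myparagraph{Documents and DTDs}
Let $\Gamma$ be a finite set of tags and $\bar\Gamma=\set{\bar a\mid a\in\Gamma}$ a
disjoint copy. The \emph{forests} form the least set of words over $\Gamma\cup\bar\Gamma$
that contains the empty word $\varepsilon$, and contains $af\bar af'$ whenever
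$a\in\Gamma$ and $f,f'$ are forests. A \emph{document} is a word $af\bar a$, where $f$ is a
forest. We identify it with the tree it describes, and write $\Doc(\Gamma)$ for the set of
all documents.

A \emph{DTD} $\D$ consists of a root tag $r\in\Gamma$ and one rule $a\to C_a$ for each
$a\in\Gamma$, where $C_a$ is a regular expression over $\Gamma$. A tree \emph{obeys} $\D$
if, for each node with label $a$, the labels of its children form a word matching $C_a$.
The language $L(\D)$ consists of the documents that obey $\D$ and have root $r$. Draw an
edge from $a$ to $b$ when $b$ occurs in $C_a$. Two tags are \emph{mutually recursive} if
each is reachable from the other along a nonempty path.

A \emph{validator} for $L\subseteq\Doc(\Gamma)$ is a regular language $S$ with
$S\cap\Doc(\Gamma)=L$. The set $L$ is \emph{streamable} if it has a validator. We use both
terms for a DTD $\D$, meaning $L=L(\D)$.

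\myparagraph{Finite monoids}
A finite monoid $M$ \emph{recognizes} a language $S$ if $S=\alpha^{-1}(\alpha(S))$ for some
morphism $\alpha$ from words to $M$. A language is regular exactly when some finite monoid
recognizes it. A group \emph{divides} $M$ if it is a quotient of a subsemigroup of $M$.
If $e\in M$ is idempotent, then $eMe$ is a monoid with neutral element $e$.
We need two standard facts.

\begin{lemma}\label{l:monoid}
Let $N$ be a finite monoid.
\begin{enumerate}
\item There is an idempotent $e\in N$ such that $eNe$ is a group.
\item If a product of elements of $N$ is invertible, then so is every factor.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first point choose an idempotent $e$ with $eNe$ of least size, and let
$e'\in eNe$ be idempotent. Then $e'Ne'\subseteq eNe$, so the two sets are equal and
$e\in e'Ne'$. Hence $e=ee'=e'$. Every element of $eNe$ has an idempotent power, which must
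be $e$, so every element is invertible in $eNe$.

For the second point let $uv$ be invertible. Then $v$ has the left inverse $(uv)^{-1}u$.
So the map $s\mapsto vs$ is injective, hence surjective, and $v$ has a right inverse too.
Thus $v$ and $u=(uv)v^{-1}$ are invertible. Longer products follow by induction.
\qed
\end{proof}

\myparagraph{Finite quotients of groups}
Let $\Pi$ be a finite group presentation, and $w$ a word over its generators and their
inverses. We say that $(\Pi,w)$ is \emph{separable in} a group $G$ if some morphism from
the group presented by $\Pi$ to $G$ maps $w$ to an element other than $1$. The next theorem
is known as the undecidability of the word problem for finite groups.

\begin{theorem}[Slobodskoi~\cite{Slo81}; see also \cite{BW15}]\label{thm:slo}
It is undecidable, given $\Pi$ and $w$, whether $(\Pi,w)$ is separable in some finite group.
\end{theorem}

\section{Main result}

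Call a DTD \emph{simple} if it meets the following conditions:
\begin{itemize}
\item no tag occurs twice in the right-hand side of a rule;
\item the right-hand side for the root tag is a single word of length three;
\item all other tags are mutually recursive, and the root tag occurs in no right-hand side.
\end{itemize}
By the first condition the rules are deterministic, as the XML standard requires.

\begin{theorem}\label{thm:main}
The streamability problem is undecidable for simple DTDs.
\end{theorem}

The reduction passes through an intermediate object, a finite graph that we call a diagram.
In Section~\ref{sec:diagrams} we turn a pair $(\Pi,w)$ into a diagram that is separable in
the same groups (Lemma~\ref{l:diagram}). In Section~\ref{sec:dtd} we turn a diagram into a
simple DTD that is streamable exactly when the diagram is separable in a finite group
(Lemma~\ref{l:dtd}). Together with Theorem~\ref{thm:slo}, the two lemmas prove
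Theorem~\ref{thm:main}. Section~\ref{sec:app} collects the consequences.

\section{From presentations to diagrams}\label{sec:diagrams}

Consider a finite graph with three disjoint layers of vertices $X,Y,Z$ and edges
$E\subseteq(X\times Y)\cup(Y\times Z)$. A \emph{path of} a pair $(x,z)\in X\times Z$ is a
word $xyz$ such that $(x,y),(y,z)\in E$. A \emph{diagram} $\Delta$ is such a graph together
with
\begin{itemize}
\item a set $P\subseteq X\times Z$ of \emph{filled} pairs, each having at least one path,
such that every vertex and every edge lies on a path of a filled pair;
\item a \emph{test pair} $(x_*,z_*)$ having exactly two paths, $x_*y_0z_*$ and $x_*y_1z_*$.
\end{itemize}
A \emph{labelling} in a group $G$ is a map $\gamma:E\to G$. The value of a path is
$\gamma(xyz)=\gamma(x,y)\gamma(y,z)$. A pair \emph{commutes} if all its paths have the same
value. A labelling is \emph{separating} if all filled pairs commute and the test pair does
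not. The diagram is \emph{separable in} $G$ if it has a separating labelling in $G$.

\begin{lemma}\label{l:diagram}
Given $(\Pi,w)$, one can compute a diagram $\Delta$ such that, for every group $G$, the pair
$(\Pi,w)$ is separable in $G$ if, and only if, $\Delta$ is separable in $G$.
\end{lemma}

We first replace the presentation by a partial multiplication table. Then we represent each
entry of the table by a triangle. Both devices are classical: the diagram is the incidence
graph of a two-dimensional complex, and the normalization at the end of the proof is the
principal isotopy used for Latin squares.

\myparagraph{Multiplication tables}
By a \emph{letter} we mean a generator of $\Pi$ or its formal inverse. Let $A$ be the set
of words consisting of $\varepsilon$, all letters, and all prefixes of $w$ and of the
relators. Let $T\subseteq A^3$ consist of the following triples:
\begin{itemize}
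\item $(\varepsilon,a,a)$ and $(a,\varepsilon,a)$, for $a\in A$;
\item $(a,g,ag)$, for every letter $g$ and word $a$ with $ag\in A$;
\item $(g,g^{-1},\varepsilon)$, for every generator $g$;
\item $(\rho,\varepsilon,\varepsilon)$, for every relator $\rho$.
\end{itemize}
A \emph{solution} in $G$ is a map $\mu:A\to G$ such that $\mu(a)\mu(b)=\mu(c)$ for all
$(a,b,c)\in T$. A solution sends $\varepsilon$ and all relators to $1$, sends inverse
letters to inverse elements, and sends each word to the product of the values of its
letters. Solutions are therefore precisely the maps induced by morphisms from the presented
group to $G$. Hence $(\Pi,w)$ is separable in $G$ if, and only if, some solution in $G$ has
$\mu(w)\neq1$.

\myparagraph{Triangles}
Let $t_*$ be a new copy of the triple $(\varepsilon,\varepsilon,w)$, regarded as distinct
from all members of $T$. The layers of $\Delta$ are
\[
X=\set{1,2,3},\qquad
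Y=\set{a_{12},a_{23},a_{13}\mid a\in A},\qquad
Z=T\cup\set{t_*}.
\]
The vertex $a_{ij}$ has incoming edges from $i$ and from $j$. The vertex $t=(a,b,c)\in Z$
has incoming edges from $a_{12}$, $b_{23}$ and $c_{13}$. One may picture $t$ as a triangle
with corners $1,2,3$ and sides $a_{12},b_{23},c_{13}$. Every pair $(i,t)$ has exactly two
paths, through the two sides of $t$ that meet at $i$. The test pair is $(3,t_*)$, and all
other pairs are filled.

This is indeed a diagram. Each $a_{ij}$ is a side of $(\varepsilon,a,a)$ or of
$(a,\varepsilon,a)$, so the edges entering it lie on paths of filled pairs. An edge
$(a_{ij},t)$ lies on paths of both $(i,t)$ and $(j,t)$, and at least one of these pairs is
filled. No vertex is isolated.

With a labelling $\gamma$ we associate the map $\delta_\gamma:Y\to G$ given by
\[
\delta_\gamma(a_{ij})=\gamma(i,a_{ij})\,\gamma(j,a_{ij})^{-1}.
\]

\begin{lemma}\label{l:corner}
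Let $t=(a,b,c)\in Z$, and suppose that $(1,t)$ and $(2,t)$ commute under $\gamma$. Then
$(3,t)$ commutes if, and only if,
$\delta_\gamma(a_{12})\,\delta_\gamma(b_{23})=\delta_\gamma(c_{13})$.
\end{lemma}

\begin{proof}
For every side $s_{ij}$ of $t$ we have
$\gamma(i\,s_{ij}\,t)=\delta_\gamma(s_{ij})\,\gamma(j\,s_{ij}\,t)$. Using this three times,
together with the two assumptions, we get
\begin{align*}
\delta_\gamma(c_{13})\,\gamma(3\,c_{13}\,t)
&=\gamma(1\,c_{13}\,t)=\gamma(1\,a_{12}\,t)
 =\delta_\gamma(a_{12})\,\gamma(2\,a_{12}\,t)\\
&=\delta_\gamma(a_{12})\,\gamma(2\,b_{23}\,t)
 =\delta_\gamma(a_{12})\,\delta_\gamma(b_{23})\,\gamma(3\,b_{23}\,t).
\end{align*}
The claim follows by cancellation.
\qed
\end{proof}

\begin{lemma}\label{l:realize}
For every map $\delta:Y\to G$ there is a labelling $\gamma$ with $\delta_\gamma=\delta$
under which $(1,t)$ and $(2,t)$ commute for all $t\in Z$.
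\end{lemma}

\begin{proof}
Put $\gamma(i,a_{ij})=\delta(a_{ij})$ and $\gamma(j,a_{ij})=1$, so that
$\delta_\gamma=\delta$. For $t=(a,b,c)$ put
\[
\gamma(a_{12},t)=1,\qquad
\gamma(b_{23},t)=\delta(b_{23})^{-1},\qquad
\gamma(c_{13},t)=\delta(c_{13})^{-1}\delta(a_{12}).
\]
Both paths of $(1,t)$ have value $\delta(a_{12})$, and both paths of $(2,t)$ have value $1$.
\qed
\end{proof}

\myparagraph{Proof of Lemma~\ref{l:diagram}}
Let $\mu$ be a solution in $G$ with $\mu(w)\ne1$. Apply Lemma~\ref{l:realize} to the map
$\delta(a_{ij})=\mu(a)$. By Lemma~\ref{l:corner}, the pair $(3,t)$ commutes for every
$t\in T$. The pair $(3,t_*)$ does not, as
$\mu(\varepsilon)\mu(\varepsilon)=1\neq\mu(w)$. So the labelling is separating.

Conversely, let $\gamma$ be a separating labelling in $G$, and write
$\delta=\delta_\gamma$. By Lemma~\ref{l:corner}, the equation
\begin{equation}\label{eq:triangle}
\delta(a_{12})\,\delta(b_{23})=\delta(c_{13})
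\end{equation}
holds for all $(a,b,c)\in T$ and fails for $(\varepsilon,\varepsilon,w)$. Put
$u=\delta(\varepsilon_{12})$ and $v=\delta(\varepsilon_{23})$, and define
$\mu(a)=u^{-1}\delta(a_{13})v^{-1}$. Equation~\eqref{eq:triangle} for the triples
$(a,\varepsilon,a)$ and $(\varepsilon,a,a)$ gives
\[
\delta(a_{12})=u\,\mu(a),\qquad
\delta(a_{23})=\mu(a)\,v,\qquad
\delta(a_{13})=u\,\mu(a)\,v .
\]
For arbitrary $a,b,c\in A$, equation~\eqref{eq:triangle} is thus equivalent to
$\mu(a)\mu(b)=\mu(c)$. Hence $\mu$ is a solution, and
$\mu(w)\ne\mu(\varepsilon)\mu(\varepsilon)=1$.
\qed

\section{Group separability reduces to regular separability}\label{sec:dtd}

We now pass from diagrams to DTDs.

\begin{lemma}\label{l:dtd}
Given a diagram $\Delta$, one can compute a simple DTD $\D$ with the following properties.
\begin{enumerate}
\item If $\Delta$ is separable in a finite group, then $\D$ is streamable.
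\item If a finite monoid $M$ recognizes a validator for $\D$, then $\Delta$ is separable in
a group that divides $M$.
\end{enumerate}
\end{lemma}

Write $V=X\cup Y\cup Z$. The set of tags is $\Gamma=V\cup P\cup\set r$, where $r$ is a new
root tag. For $i\in\set{0,1}$, the DTD $\D_i$ has the rules
\begin{align*}
r&\ \to\ x_*\;y_i\;z_*,\\
p&\ \to\ x\;\Big(\textstyle\sum_{xyz\text{ a path of }p}y\Big)\;z
   &&\text{for }p=(x,z)\in P,\\
v&\ \to\ \Big(\textstyle\sum_{p\in P}p\Big)^{*}
   &&\text{for }v\in V,
\end{align*}
where sums denote union. We write $L_i=L(\D_i)$ and take $\D=\D_0$. This DTD is simple. In
particular, all tags in $V\cup P$ are mutually recursive, since every vertex lies on a path
of a filled pair.

The two DTDs differ only in the middle child of the root. The difficulty for an automaton
is that it cannot locate this child among the other nodes with labels in $Y$. It may still
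be able to infer the label from a global invariant.

\begin{example}
Let $X=\set{x_*,x_0,x_1}$, $Y=\set{y_0,y_1}$ and $Z=\set{z_*,z_0,z_1}$. Let $y_i$ have
edges from $x_*$ and $x_i$, and edges to $z_*$ and $z_i$. Fill the four pairs $(x_*,z_i)$
and $(x_i,z_*)$. In a document from $L_0$, the factor $\bar y_1z_*$ occurs once for each
node labelled $(x_1,z_*)$. In a document from $L_1$ it occurs one more time. So counting
modulo $2$ separates $L_0$ from $L_1$.
\end{example}

We prove Lemma~\ref{l:dtd} in three steps.
\begin{enumerate}
\item We show that a finite automaton detects every error, except possibly a wrong middle
child of the root. So it only remains to separate $L_0$ from $L_1$.
\item We turn a separating labelling in a finite group into a regular separator.
\item We turn a regular separator into a separating labelling in a finite group.
\end{enumerate}

\myparagraph{Step 1: Detecting local errors}
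Call the following words of length two \emph{admissible}:
\begin{enumerate}
\item[(a)] $p\,x$ and $\bar z\,\bar p$ for $p=(x,z)\in P$, as well as $r\,x_*$ and
$\bar z_*\,\bar r$;
\item[(b)] $\bar v\,v'$ for $(v,v')\in E$;
\item[(c)] $v\,\bar v$, \ $v\,p$, \ $\bar p\,p'$ and $\bar p\,\bar v$, for $v\in V$ and
$p,p'\in P$.
\end{enumerate}
Let $R$ be the regular language of words that begin with $r$ and have only admissible
factors of length two.

\begin{proposition}\label{p:local}
We have $R\cap\Doc(\Gamma)=L_0\cup L_1$. Consequently, $\D$ is streamable if, and only if,
$L_0$ and $L_1$ are regular separable.
\end{proposition}

\begin{proof}
Inspecting the rules shows that $L_0\cup L_1\subseteq R$. Conversely, take a document in
$R$. Its root is labelled $r$. No other node is, because no admissible word ends with the
opening tag $r$.

Consider a node labelled $v\in V$. The opening tag $v$, and every closing tag $\bar p$ with
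$p\in P$, can only be followed by an opening tag from $P$ or by a closing tag. Hence all
children of this node have labels in $P$.

Consider now a node labelled $p=(x,z)\in P$. Its first child is labelled $x$. The tag
$\bar x$ can only be followed by an opening tag $y$ with $(x,y)\in E$, so there is a second
child, labelled by such a $y$. Likewise there is a third child, labelled by some $z'$ with
$(y,z')\in E$. The tag $\bar z'$ can only be followed by a closing tag. Since the word is a
document, this closing tag is $\bar p$, and admissibility gives $z'=z$. So the children
spell a path of $p$. By the same argument the children of the root spell a path of
$(x_*,z_*)$. The document thus belongs to $L_0$ or to $L_1$.

For the last claim note that $L_0\cap L_1=\emptyset$. A validator for $\D$ therefore
includes $L_0$ and avoids $L_1$. Conversely, if a regular language $S$ includes $L_0$ and
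avoids $L_1$, then $S\cap R$ is a validator.
\qed
\end{proof}

\myparagraph{Step 2: From a labelling to a separator}
Here the automaton counts factors of length two, as in the example, but it does so in a
group that need not be commutative.

\begin{lemma}\label{l:tosep}
If $\Delta$ is separable in a finite group, then $L_0$ and $L_1$ are regular separable.
\end{lemma}

\begin{proof}
Let $\gamma$ be a separating labelling in a finite group $G$. For $p\in P$, let $\gamma(p)$
be the common value of the paths of $p$. We assign weights to words of length two:
\begin{itemize}
\item $\bar v\,v'$ has weight $\gamma(v,v')$, for $(v,v')\in E$;
\item $\bar z\,\bar p$ has weight $\gamma(p)^{-1}$, for $p=(x,z)\in P$;
\item all other words of length two have weight $1$.
\end{itemize}
The weight of a longer word is the product, from left to right, of the weights of all its
factors of length two. A finite automaton computes it by storing the last tag and an
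element of $G$.

We claim that every tree which obeys the rules and has its root in $V\cup P$ has weight $1$.
The proof is by induction on the tree. If the root is in $V$, then the factors not contained
in the subtree of a child are of type (c), and have weight $1$. If the root is $p\in P$ and
its children spell $xyz$, then the tree has weight
\[
\gamma(x,y)\,\gamma(y,z)\,\gamma(p)^{-1}=1 .
\]

It follows that every document in $L_i$ has weight $\gamma(x_*y_iz_*)$. These two values
differ, so the words of weight $\gamma(x_*y_0z_*)$ form a regular separator.
\qed
\end{proof}

\myparagraph{Step 3: From a separator to a labelling}
An arbitrary automaton need not behave like a group. We force it to, by pasting a suitable
idempotent forest below every node with a label in $V$.

\begin{lemma}\label{l:tolab}
Suppose that a finite monoid $M$ recognizes a language that includes $L_0$ and avoids
$L_1$. Then $\Delta$ is separable in a group that divides $M$.
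\end{lemma}

\begin{proof}
Let $\alpha$ be the recognizing morphism, so that
$\alpha(L_0)\cap\alpha(L_1)=\emptyset$. Let $\F$ be the set of forests all of whose trees
obey the rules and have their roots in $P$. These are exactly the forests allowed between
$v$ and $\bar v$, for any $v\in V$. The set $\F$ contains $\varepsilon$ and is closed under
concatenation, so $N=\alpha(\F)$ is a submonoid of $M$. By Lemma~\ref{l:monoid} there is an
idempotent $e\in N$ such that
\[
K=eNe
\]
is a group. Let $H$ be the group of invertible elements of the monoid $eMe$. Then $K$ is a
subgroup of $H$. As $K\subseteq N$, for every $k\in K$ we can fix a forest $f_k\in\F$ with
$\alpha(f_k)=k$. For a word $u$ write
\[
[u]=e\,\alpha(u)\,e\ \in\ eMe .
\]

Let $xyz$ be a path of a filled pair $p$, and let $k_1,k_2,k_3\in K$. The word
\[
u\ =\ p\ \ x\,f_{k_1}\,\bar x\ \ y\,f_{k_2}\,\bar y\ \ z\,f_{k_3}\,\bar z\ \ \bar p
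\]
belongs to $\F$, so $[u]\in K$. Put $g_0=[p\,x]$, $g_1=[\bar x\,y]$, $g_2=[\bar y\,z]$ and
$g_3=[\bar z\,\bar p]$. Since $k_j=ek_je$, we obtain
\begin{equation}\label{eq:closed}
g_0\,k_1\,g_1\,k_2\,g_2\,k_3\,g_3\ \in\ K\qquad\text{for all }k_1,k_2,k_3\in K .
\end{equation}
In particular, $g=g_0g_1g_2g_3$ belongs to $K$. By Lemma~\ref{l:monoid} applied to $eMe$,
all of $g_0,\dots,g_3$ belong to $H$.

Let $H'=\set{h\in H\mid hKh^{-1}=K}$ be the normalizer of $K$ in $H$. We claim that
$g_0,\dots,g_3\in H'$. Fix $j\in\set{1,2,3}$ and put $h=g_0\cdots g_{j-1}$. In
\eqref{eq:closed}, let $k_j=k$ be arbitrary and let the other two elements be $e$. This
gives $hkh^{-1}g\in K$, and hence $hkh^{-1}\in K$. As $K$ is finite, $h\in H'$. Thus the
group $H'$ contains $g_0$, $g_0g_1$, $g_0g_1g_2$ and $g$, which proves the claim.

The quotient $G=H'/K$ is a group dividing $M$. Every edge $(v,v')\in E$ lies on a path of a
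filled pair, so $[\bar v\,v']\in H'$ by the claim. We may therefore define a labelling in
$G$ by
\[
\gamma(v,v')=[\bar v\,v']\,K .
\]
It remains to check that $\gamma$ is separating.

Let $xyz$ be a path of a filled pair $p=(x,z)$. With the notation above,
$g_0g_1g_2g_3\in K$ yields
\[
\gamma(xyz)=g_1g_2K=g_0^{-1}g_3^{-1}K=[p\,x]^{-1}\,[\bar z\,\bar p]^{-1}K .
\]
The right-hand side does not depend on $y$. Hence every filled pair commutes.

Suppose that the test pair commutes too. Then there is $k\in K$ such that
\begin{equation}\label{eq:confuse}
[\bar x_*\,y_0]\,[\bar y_0\,z_*]\,k\ =\ [\bar x_*\,y_1]\,[\bar y_1\,z_*].
\end{equation}
Consider the documents
\begin{align*}
u_0&\ =\ r\ \ x_*\,f_e\,\bar x_*\ \ y_0\,f_e\,\bar y_0\ \ z_*\,f_k\,\bar z_*\ \ \bar r
   \ \in\ L_0,\\
u_1&\ =\ r\ \ x_*\,f_e\,\bar x_*\ \ y_1\,f_e\,\bar y_1\ \ z_*\,f_e\,\bar z_*\ \ \bar r
   \ \in\ L_1 .
\end{align*}
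Using $ee=e$, $ek=k$ and \eqref{eq:confuse}, we compute
\begin{align*}
\alpha(u_0)
&=\alpha(r\,x_*)\;[\bar x_*\,y_0]\,[\bar y_0\,z_*]\,k\;\alpha(\bar z_*\,\bar r)\\
&=\alpha(r\,x_*)\;[\bar x_*\,y_1]\,[\bar y_1\,z_*]\;\alpha(\bar z_*\,\bar r)
 \ =\ \alpha(u_1).
\end{align*}
This contradicts $\alpha(L_0)\cap\alpha(L_1)=\emptyset$. So the test pair does not commute.
\qed
\end{proof}

\myparagraph{Proof of Lemma~\ref{l:dtd}}
The first property follows from Lemma~\ref{l:tosep} and Proposition~\ref{p:local}. The
second follows from Lemma~\ref{l:tolab}, because a validator for $\D$ includes $L_0$ and
avoids $L_1$.
\qed

\section{Applications}\label{sec:app}

Our first corollary strengthens Kopczy\'nski's theorem~\cite{Kop16} on visibly pushdown
languages. It is immediate from Proposition~\ref{p:local} and the proof of
Theorem~\ref{thm:main}.

\begin{corollary}
Regular separability is undecidable for the languages of two simple DTDs that differ in a
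single symbol of the root rule.
\end{corollary}

The next one shows that no effectively checkable family of finite obstructions, such as
pumping patterns, accounts for all non-streamable DTDs.

\begin{corollary}
The non-streamable DTDs are not recursively enumerable. Moreover, no computable function of
a streamable DTD bounds the number of states of the smallest automaton for a validator.
\end{corollary}

\begin{proof}
Both $L(\D)$ and $\Doc(\Gamma)\setminus L(\D)$ are effectively visibly pushdown
languages~\cite{AM04}, and so are context-free. Hence one can decide whether a given finite
automaton accepts all words of the first language and no word of the second. The streamable
DTDs are therefore recursively enumerable. If either claim failed, streamability would be
decidable.
\qed
\end{proof}

The reduction also gives information about the structure of validators.

\begin{corollary}
For every finite simple group $G$ there is a streamable DTD such that $G$ divides every
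finite monoid that recognizes a validator for it.
\end{corollary}

\begin{proof}
Take a finite presentation $\Pi$ of $G$ and a word $w$ that is nontrivial in $G$. Let $\D$
be the DTD given by Lemmas~\ref{l:diagram} and~\ref{l:dtd}. It is streamable, since
$(\Pi,w)$ is separable in $G$. If $M$ recognizes a validator, then $(\Pi,w)$ is separable in
some group $G'$ dividing $M$. So there is a nontrivial morphism from $G$ to $G'$. It is
injective because $G$ is simple, and thus $G$ divides $M$.
\qed
\end{proof}

A language definable in first-order logic with modular counting quantifiers is recognized by
a finite monoid all of whose subgroups are solvable~\cite{STT95}. Taking $G=A_5$, we obtain a
streamable DTD with no validator in this logic. In particular, it cannot be validated by
local tests combined with counting factors modulo fixed numbers.

Finally we turn to regular tree languages, given by tree automata, and bound the number of
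tags. We use the homomorphism lemma of~\cite{CCLP17}. It is stated there for
letter-to-letter morphisms, and in~\cite{CZ20} for all rational transductions.

\begin{lemma}[\cite{CCLP17,CZ20}]\label{l:hom}
Let $h$ be a morphism of free monoids over finite alphabets. Then $h(L)$ and $L'$ are regular
separable if, and only if, $L$ and $h^{-1}(L')$ are regular separable.
\end{lemma}

\begin{proof}
If $S$ includes $h(L)$ and avoids $L'$, then $h^{-1}(S)$ includes $L$ and avoids
$h^{-1}(L')$. If $S$ includes $L$ and avoids $h^{-1}(L')$, then $h(S)$ includes $h(L)$ and
avoids $L'$. Both operations preserve regularity.
\qed
\end{proof}

\begin{corollary}
The streamability problem for regular tree languages is undecidable over two tags, and
decidable over one tag.
\end{corollary}

\begin{proof}
Let $\D$ be a DTD over $\Gamma$, let $L=L(\D)$, and let $B$ be a set of two tags. Assign to
the tags in $\Gamma$ distinct codes in $B^n$, for some $n\ge1$. If $a$ has the code
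$b_1\cdots b_n$, put $h(a)=b_1\cdots b_n$ and $h(\bar a)=\bar b_n\cdots\bar b_1$. The
morphism $h$ is injective. On trees it replaces every node by a chain of $n$ nodes. So $h(L)$
is effectively a regular tree language: a tree automaton guesses, for each node, the
original tag and the position in the chain, and checks the rules of $\D$.

A word $u$ is a document if, and only if, $h(u)$ is one. To see this, check both words with
a stack. If the stack holds $a_1\cdots a_m$ after a prefix of $u$, then it holds
$h(a_1\cdots a_m)$ after the image of this prefix. The block $h(\bar a)$ is then popped
successfully exactly when $m\geq1$ and $a=a_m$. The stack for $h(u)$ can become empty only
between blocks, and it does so exactly when the stack for $u$ does. Consequently,
\[
h^{-1}\big(\Doc(B)\setminus h(L)\big)=\Doc(\Gamma)\setminus L .
\]
By Lemma~\ref{l:hom}, $h(L)$ is streamable if, and only if, $L$ is streamable. Undecidability
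over $B$ follows from Theorem~\ref{thm:main}.

Over a single tag $a$, the forests are just the balanced words. A regular tree language $L$
is streamable exactly when the visibly pushdown language $\set{f\mid af\bar a\in L}$ is the
intersection of a regular language with the set of balanced words. This is decidable by the
theorem of B\'ar\'any, L\"oding and Serre~\cite{BLS06}.
\qed
\end{proof}

\end{document}
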